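\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\eps{\varepsilon}
\def\ii{\mathrm{i}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\def\M{\mathcal{M}}
\def\R{\mathcal{R}}
\def\bc{\mathbf{c}}
\def\be{\mathbf{e}}
\def\ff{\mathsf{f}}
\def\TT{\mathsf{T}}
\def\Hout{H_{\mathrm{out}}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Instability of all the outer semimajor axes in the planetary problem,\\ with the sharp distance and time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Clarke, Fejoz and Guardia have shown that the outer semimajor axis of the spatial $4$-body problem can follow any finite itinerary. We prove that, for any number $n\geq3$ of planets and any masses, the ellipses of planets $2,\dots,n$ can simultaneously follow any finite itinerary along which the second semimajor axis and the total angular momentum are fixed. In particular $n-2$ semimajor axes vary independently, while the ellipses stay well separated. The construction is uniform as the size $\rho$ of the planetary masses tends to $0$, and we match it with a stability theorem. With three planets, instability in polynomial time sets in exactly when the outer planet is at a distance of order $1/\rho$, and the shortest instability time is of order $\rho^{-9/2}$.
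\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{How stable are semimajor axes?}

Consider a Sun of mass $m_0$ and $n$ planets of masses $\rho m_1,\dots,\rho m_n$, moving in space under Newton's law. In the \emph{hierarchical} problem, $\rho=1$ and the ratios of consecutive semimajor axes $a_j/a_{j+1}$ are small. In the \emph{planetary} problem, $\rho$ tends to $0$.

Laplace and Lagrange found that the $a_j$ have no secular variation at first order in $\rho$. If the $a_j$ are of order one and the motions are nearly circular and coplanar, the $a_j$ are stable for all times on a set of positive measure \cite{Arnold,Fejoz}, and for exponentially long times on all orbits \cite{Nekhoroshev,Niederman}. Large changes are known to occur when an ellipse is nearly a parabola \cite{Moser} or when two planets nearly collide \cite{BN}. See \cite{CG,GP} for recent work on instability in the $3$-body problem.

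Instability with well separated ellipses was discovered by Clarke, Fejoz and Guardia. Building on \cite{FG,CFG1}, they proved in \cite{CFG2} that, if $n=3$ and $m_0\neq m_1$, then $a_3$ and the normalized angular momentum of planet $2$ can follow any finite itinerary. Their orbits satisfy $a_1=1\ll a_2\ll a_3^{1/3}$. Their bound on the drifting time is $a_3^{25/2}a_2^{-29/2}$ for fixed masses, and they give the bound $\rho^{-35/3}$ in the planetary problem.

This leaves three questions. Can several semimajor axes drift independently? How distant must a planet be for its semimajor axis to be unstable? How long does the instability really take? We answer the first for any number of planets and the other two for three planets.

\subsection{Main results}

We use the osculating elements of the Jacobi coordinates. Let $\be_j$ be the eccentricity vector of planet $j$ and $e_j=|\be_j|$. Let $\tilde C_j$ be its normalized angular momentum, which is normal to the ellipse and has length $\sqrt{1-e_j^2}$. Given scales $1=R_1\leq R_2\leq\dots\leq R_n$, put
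\[
\E_j=(\bc_j,\be_j),\qquad \bc_j=\sqrt{a_j/R_j}\;\tilde C_j .
\]
Thus $\E_j$ is the oriented ellipse of planet $j$, shrunk by the factor $R_j$. A solution is \emph{$b$-separated} if
\[
b\leq a_j/R_j\leq 1/b,\qquad e_j\leq1-b,\qquad a_j(1+e_j)\leq(1-b)\,a_{j+1}(1-e_{j+1})
\]
for all relevant $j$. An \emph{itinerary} is a finite sequence $(\E_2^k,\dots,\E_n^k)$, $0\leq k\leq k_*$, of tuples of oriented ellipses with a focus at the origin, such that $\E_2^k$ has semimajor axis $1$ and $\bc_n^k$ does not depend on $k$. Finally, set
\begin{equation}\label{eq:T}
T_3=\frac{R_3^{7/2}}{\rho R_2},\qquad T_j=\frac{R_j^{7/2}}{\rho R_{j-1}^2}\quad(j\geq4).
\end{equation}

\begin{theorem}[Main theorem]\label{thm:main}
Let $n\geq3$ and $m_0,\dots,m_n>0$. For every itinerary and all $\delta,P>0$, there are $K,B,b>0$ with the following property. Let $\rho=1$ or $0<\rho\leq\min(1,m_0/2m_1)$, and let
\begin{equation}\label{eq:regime}
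R_2\geq K,\qquad R_3\geq K R_2^3/\rho,\qquad R_{j+1}\geq R_j^3\quad(3\leq j<n),\qquad R_n\leq(R_2/\rho)^P.
\end{equation}
Then there are times $0=t_0<\dots<t_{k_*}$, with $t_{k+1}-t_k\leq BT_n$, and a nonempty open set of initial conditions whose solutions are $b$-separated on $[0,t_{k_*}]$ and satisfy
\[
|\E_j(t_k)-\E_j^k|\leq\delta\qquad(2\leq j\leq n,\ 0\leq k\leq k_*).
\]
\end{theorem}

The second theorem goes in the opposite direction. We write $\Delta$ for the oscillation of a quantity over $[0,T]$.

\begin{theorem}\label{thm:stab}
Let $n=3$ and $b,P>0$, and consider a solution which is $b$-separated on $[0,T]$.
\begin{enumerate}[(a)]
\item Fix $R_2$. There is $B$ such that, for small $\rho$, any $R_3\geq R_2$ and $T\leq\rho^{-P}$,
\[
\Delta a_1+\Delta a_2\leq B\rho^{1/200},\qquad \Delta a_3/R_3\leq B\,(\rho R_3+\rho^{1/200}).
\]
\item Let $\rho=1$. There is $B$ such that, for large $R_2$, any $R_3\geq R_2^2$ and $T\leq R_2^P$,
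\[
\Delta a_1+\Delta a_2/R_2\leq BR_2^{-3/2},\qquad \Delta a_3/R_3\leq BR_3/R_2^3 .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[The instability time]\label{cor:time}
Let $n=3$. Fix $b$ small enough and then $R_2$ large enough. Let $T_*(\rho)$ be the infimum, over all $R_3\geq R_2$, of the times in which a $b$-separated solution can double one of its semimajor axes. Then there is $B$ such that, for all small $\rho$,
\[
B^{-1}\rho^{-9/2}\leq T_*(\rho)\leq B\rho^{-9/2}.
\]
\end{corollary}

A few comments are in order.
\begin{itemize}
\item Taking $\rho=1$, $n=3$, $|\bc_3^k|=1/2$ and dividing lengths by $R_3$, one recovers the main theorem of \cite{CFG2}, without the hypothesis $m_0\neq m_1$. For general $n$, one may prescribe independently $a_3,\dots,a_n$, the vectors $\tilde C_2,\dots,\tilde C_{n-1}$ and the pericenters of planets $2,\dots,n$.

\item The two restrictions on itineraries are forced. The vector $\bc_n$ is, up to a small error, a fixed multiple of the total angular momentum. Theorem \ref{thm:stab} shows that $a_1$ and $a_2$ cannot drift in polynomial time, already when $n=3$.

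\item The equations of motion show that a change of order $R_n$ in $a_n$ takes a time at least of order $R_n^{7/2}/(\rho R_{n-1}^2)$; see \eqref{eq:speed}. So the time in Theorem \ref{thm:main} is optimal up to a constant if $n\geq4$, and also if $n=3$ and $R_2$ is fixed. If $n=3$ and $R_2\to\infty$, a factor $R_2$ separates the two bounds.

\item By Theorem \ref{thm:stab}, the condition $R_3\geq KR_2^3/\rho$ is sharp up to the value of $K$, both as $\rho\to0$ and as $R_2\to\infty$. We do not claim that the conditions $R_{j+1}\geq R_j^3$ are sharp.

\item We prove nothing about longer than polynomial times. In particular, our results do not decide whether semimajor axes of order one eventually drift along separated solutions when $\rho$ is small.
\end{itemize}

\subsection{Remark on the energy balance}

Once $a_1$ and $a_2$ are frozen, the only energy that the inner planets can give to planet $3$ is their interaction energy, of order $\rho^2/a_2^3$. The Keplerian energy of planet $3$ is of order $\rho/a_3$. The two balance at $a_3\sim a_2^3/\rho$, which explains the threshold.

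The planetary statement of \cite{CFG2} (Theorem 3 of the arXiv version) allows $a_3$ to be of order $\rho^{-2/3}$. The scaling used there preserves the ordering of the frequencies, but not that of the energies. Theorem \ref{thm:stab}(a) shows that $a_3$ is in fact stable at that distance, so the statement has to be restricted to $a_3\gtrsim1/\rho$. This remark does not concern the result of \cite{CFG2} for fixed masses.

\subsection{Main ideas of the proofs}

As in \cite{CFG1,CFG2}, the source of instability is the Lidov--Kozai separatrix of the two inner planets, whose splitting for $m_0\neq m_1$ is due to Fejoz and Guardia \cite{FG}. The fact that an excursion along it acts on planet $3$ through the tilt of the second ellipse also comes from \cite{CFG1,CFG2}. We do not use transition chains or twist conditions. The steps are the following.
\begin{itemize}
\item We average the two inner mean anomalies, uniformly in $\rho$, and compute the splitting, including the case of equal masses (Sections \ref{sec:secular} and \ref{sec:first}).
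\item We show that the times of the excursions can be chosen freely, one after the other, in view of the present state of the system (Section \ref{sec:shadow}).
\item This choice turns the quadrupole moment of the inner planets into a control (Section \ref{sec:quad}). We use it to steer ellipse $3$. Ellipse $3$ then serves as a control for ellipse $4$, and so on (Section \ref{sec:proof}).
\end{itemize}
Steering slow variables by choosing the symbols of a fast chaotic motion is an idea of Gelfreich and Turaev \cite{GT}, developed in \cite{BDG}. Theorem \ref{thm:stab} is proved in Section \ref{sec:stab}. It combines Lochak's periodic averaging \cite{Lochak} with a second averaging on the energy level, which gives the exact threshold.

\section{The Hamiltonian and its scales}

Let $x_j$ be the position of body $j$ and $\bar x_j$ the barycenter of bodies $0,\dots,j$. Put
\[
M_j=m_0+\rho(m_1+\dots+m_j),\qquad \mu_j=m_jM_{j-1}/M_j,\qquad q_j=x_j-\bar x_{j-1},\qquad p_j=\mu_j\dot q_j.
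\]
The Hamiltonian, divided by $\rho$, is
\[
H=\sum_{j=1}^nF_j+\sum_{1\leq i<j\leq n}V_{ij},\qquad F_j=\frac{|p_j|^2}{2\mu_j}-\frac{\mu_jM_j}{|q_j|}=-\frac{\mu_j^3M_j^2}{2L_j^2},\qquad L_j=\mu_j\sqrt{M_ja_j}.
\]
With $r=x_j-\bar x_i$ and $P_k$ the Legendre polynomials,
\begin{equation}\label{eq:legendre}
V_{ij}=m_j\Big(\frac{M_i}{|r|}-\frac{M_{i-1}}{|x_j-\bar x_{i-1}|}-\frac{\rho m_i}{|x_j-x_i|}\Big)
=-\rho\mu_im_j\sum_{k\geq2}\sigma_{ik}\frac{|q_i|^k}{|r|^{k+1}}P_k(\hat q_i\cdot\hat r),
\end{equation}
where $\sigma_{ik}=(M_{i-1}/M_i)^{k-1}-(-\rho m_i/M_i)^{k-1}$. A hat on a vector denotes its direction. Note that $V_{ij}$ depends only on $q_i,\dots,q_j$, and that $r=q_j$ if $j=i+1$. The flow of $L_j$ advances the mean anomaly $\ell_j$. We write
\[
\nu_j=\partial F_j/\partial L_j,\qquad C_j=q_j\times p_j=L_j\tilde C_j,\qquad S_j=C_1+\dots+C_j,\qquad S=S_2.
\]

\paragraph{Conventions.} The \emph{scaled variables} are $(q_j/R_j,R_j^{1/2}p_j)$. In these variables, the contribution of planet $j$ to the Poisson bracket carries a factor $R_j^{-1/2}$. For a function on phase space, $O(\alpha)$ bounds also its derivatives up to any fixed order, in the scaled variables unless other coordinates are specified. The constants in $O$, $\lesssim$ and $\asymp$ may depend on the $m_j$, on $P$ and on a compact set containing the ellipses, but not on $\rho$, $K$ or the $R_j$. In Sections \ref{sec:secular}--\ref{sec:proof}, $o(1)$ tends to $0$ as $K\to\infty$, uniformly under \eqref{eq:regime}. The letter $N$ denotes an exponent which can be taken as large as we wish.

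\medskip
Let $w_j=\rho R_{j-1}^2/R_j^3$ and $w_{n+1}=0$. Since $V_{ij}=O(\rho R_i^2/R_j^3)$, we have $\dot L_n=O(w_n)$. This is the speed limit
\begin{equation}\label{eq:speed}
|\dot a_n|/R_n\lesssim \rho R_{n-1}^2R_n^{-7/2}.
\end{equation}
Put
\[
\eps=R_2^{-1/2},\qquad v=w_2=\rho\eps^6,\qquad\beta=\rho\eps^3.
\]
Under \eqref{eq:regime},
\begin{equation}\label{eq:scales}
\frac1{R_3}\leq\frac vK,\qquad \frac{w_3}v\leq\eps^8,\qquad vR_3^{3/2}\geq K^{3/2}\eps^{-3},\qquad w_3R_3^{3/2}\leq\eps^5,\qquad T_j=o(R_{j+1}^{3/2}),
\end{equation}
and $T_n$ is bounded by a power of $1/\beta$. For $j\geq3$, the non-Keplerian force on planet $j$ is
\begin{equation}\label{eq:force}
\mu_{j-1}m_j\frac{w_j}{R_j}\left(\ff\Big(\frac{q_{j-1}\otimes q_{j-1}}{R_{j-1}^2},\frac{q_j}{R_j}\Big)+O(\eps^4)\right),\qquad
\ff(Q,r)=\nabla_r\frac{3\,r\cdot Qr-|r|^2\operatorname{tr}Q}{2|r|^5}.
\end{equation}
Moreover $\dot S_{j-1}=-\dot C_j+O(w_{j+1})$, and $w_{j+1}\leq\eps^4w_j$.

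\section{The secular Hamiltonian of the two inner planets}\label{sec:secular}

\subsection{Averaging}

In the proof of Theorem \ref{thm:main} we may change $R_2$ by a factor $1+o(1)$. We therefore assume that
\begin{equation}\label{eq:dioph}
\nu_1/\nu_2\in\sqrt2+\mathbb Z\qquad\text{when }d:=|a_1-1|+|a_2/R_2-1|\text{ vanishes.}
\end{equation}
Let $\Hout=\sum_{j\geq3}F_j+\sum_{3\leq i<j}V_{ij}$. Angle brackets denote the average over $\ell_1,\ell_2$.

\begin{proposition}\label{prop:nf}
There is a symplectic change of variables, $O(\beta)$-close to the identity, which transforms $H$ into
\[
F_1+F_2+\bar V+\bar W+\Hout+O\big((\beta+d)^N\big).
\]
The functions $\bar V=\langle V_{12}\rangle+O(\beta v)$ and $\bar W=O(w_3)$ commute with $L_1$ and $L_2$. The function $\bar V$ depends only on the two inner ellipses and is invariant under rotations.

If $\rho=1$ and $n=3$, the same holds for large $R_2$ and all $R_3\geq R_2^2$, without \eqref{eq:dioph} and with a remainder $O(\beta^N)$.
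\end{proposition}

\begin{proof}
Let $\nu=(\nu_1,\nu_2)$ and $k\in\mathbb Z^2$ with $k_1\neq0$. If $|k_2|\nu_2\leq\nu_1/2$, then $|k\cdot\nu|\gtrsim1$. Otherwise $\nu_2\gtrsim1/|k|$, and \eqref{eq:dioph} gives $|k\cdot\nu|\gtrsim\nu_2/|k_1|\gtrsim|k|^{-2}$ at $d=0$.

Let $f=\sum f_k=O(\alpha)$ be expanded in Fourier series in $(\ell_1,\ell_2)$. Define
\[
\chi=\sum_{k_1=0,\,k_2\neq0}\frac{f_k}{\ii\,k\cdot\nu}+\sum_{k_1\neq0}\varphi(|k|^2\,k\cdot\nu)\frac{f_k}{\ii\,k\cdot\nu},
\]
where $\varphi$ is smooth and even, vanishes near $0$, and equals $1$ outside a small fixed interval. The first sum is $O(\alpha\eps^{-3})$ and the second is $O(\alpha)$. The cut-off affects only harmonics with $|k|\gtrsim d^{-1/3}$ and $|k|\gtrsim\eps^{-3}$. Hence $\{\chi,F_1+F_2\}=f-\langle f\rangle$, up to an error which is $O(d^N)$ and also $O(\eps^N)$. The last bound does not use \eqref{eq:dioph}.

Start from $f=H-F_1-F_2-\Hout=O(v)$ and compose $H$ with the time-one map of $\chi$. The vector field of $\Hout$ is $O(R_3^{-3/2})=O(v)$. So each such step multiplies the size of the non-averaged part by $O(v\eps^{-3})=O(\beta)$, and finitely many steps suffice. Let $\bar V$ be the result of the same procedure applied to $F_1+F_2+V_{12}$ alone. All the other terms contain one of the $V_{ij}$ with $i\leq2<j$, and so are $O(w_3)$.
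\end{proof}

\subsection{Expansion of $\bar V$}

Let $\Gamma=\sqrt{1-e_2^2}$. The \emph{frame of ellipse $2$} is the direct orthonormal frame with first axis along $\be_2$ and third axis along $C_2$. In this frame, identified with $\mathbb C\times\mathbb R$, write
\[
\tilde C_1=(J,c),\qquad \be_1=(E,z),\qquad x=(J,c,E,z).
\]
The point $x$ lies on the manifold $\{\tilde C_1\cdot\be_1=0,\ |\tilde C_1|^2+e_1^2=1\}$. The flow of $|C_2|$ acts on $x$ by the rotations $(J,E)\mapsto e^{\ii\gamma}(J,E)$. Let $\bar V_0$ be the average of $\bar V$ under these rotations. Define
\begin{align*}
D&=2e_1^2-5z^2,\qquad h=3c^2-1+3D,\\
\Phi_3&=E(8e_1^2-1-35z^2+5c^2)+10czJ,\\
\Phi_4&=J^2(|J|^2-6c^2+14z^2-7|E|^2)+7E^2(3|E|^2-18z^2+2c^2-|J|^2)+56czJE.
\end{align*}

\begin{lemma}\label{lem:exp}
We have
\[
\bar V=-\rho\mu_1m_2\frac{a_1^2}{8a_2^3\Gamma^3}\,h+O(\eps^2v),\qquad \bar V-\bar V_0=\sigma v\,(\phi+O(\eps)),
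\]
where
\[
\begin{cases}
\sigma=\eps^2,\quad \phi=b_3\Re\Phi_3&\text{if }m_0\neq\rho m_1,\\
\sigma=\eps^4,\quad \phi=b_4\Re\Phi_4+h\phi_2+\phi_4&\text{if }m_0=\rho m_1\text{ (so that $\rho=1$).}
\end{cases}
\]
The coefficients $b_3,b_4$ are independent of $x$, and $|b_3|,|b_4|\asymp1$ when $e_2$ stays away from $0$ and $1$. The function $\phi_m=O(1)$ contains only the harmonics $\pm m$ in $\gamma$.
\end{lemma}

The lemma is proved in Appendix \ref{app}. In the second case, the first step of Proposition \ref{prop:nf} is normalized as explained there.

\section{First-order dynamics and the Melnikov function}\label{sec:first}

The bracket of planet $1$ is $L_1^{-1}$ times the standard bracket of the vectors $(\tilde C_1,\be_1)$. For the standard bracket, the vector field $X$ of $-h/6$ is
\begin{equation}\label{eq:kozai}
J'=-\ii cJ+5\ii zE,\qquad E'=\ii cE+3\ii zJ,\qquad z'=2\Im(\bar JE),\qquad c'=0.
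\end{equation}
It has the first integrals $c$ and $D$. For $0<c<\sqrt{3/5}$, the circle $\{e_1=0\}$ is a hyperbolic periodic orbit with exponents $\pm\kappa$, where $\kappa^2=6-10c^2$. Its separatrix was parametrized in \cite{FG}. In our variables, substitution in \eqref{eq:kozai} shows that one branch consists of the solutions $x_\gamma(t)$ given by
\begin{equation}\label{eq:sep}
z=\frac{\mathsf s}{\sqrt{15}},\quad E=\frac{\zeta\,\mathsf s}{\sqrt{10}},\quad J=\frac{\zeta(-2c+\ii\mathsf t)}{\sqrt6},\qquad
\zeta=e^{\ii(\gamma-ct)},\quad \mathsf s=\frac\kappa{\cosh\kappa t},\quad \mathsf t=\kappa\tanh\kappa t.
\end{equation}
Along them $D=0$ and $e_1^2\leq1-5c^2/3$. We will use $\mathsf s'=-\mathsf{st}$, $\mathsf t'=\mathsf s^2$, $\mathsf s^2+\mathsf t^2=\kappa^2$, and the fact that, for $m=1,2$,
\begin{equation}\label{eq:fourier}
\int_{\mathbb R}\zeta^m\mathsf s\,dt=\frac{\pi e^{\ii m\gamma}}{\cosh(\pi mc/2\kappa)}\neq0,\qquad
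\int_{\mathbb R}\zeta^m\mathsf s^2\,dt=\frac{\pi mc\,e^{\ii m\gamma}}{\sinh(\pi mc/2\kappa)}\neq0.
\end{equation}
Since $dD=0$ on $\{e_1=0\}$, the Melnikov integral
\[
M(\gamma)=\int_{\mathbb R}\{D,\phi\}(x_\gamma(t))\,dt
\]
converges absolutely.

\begin{lemma}\label{lem:mel}
If $|3c^2-1|$ is small enough, then $M$ has a zero at which $|M'|\gtrsim1$.
\end{lemma}

\begin{proof}
If $\Phi$ is multiplied by $e^{\ii m\gamma}$ under rotations, then $\{D,\Phi\}=2(\Phi'+\ii mc\,\Phi)$. Write $[\Phi]=(\ii mc)^{-1}\int(\Phi'+\ii mc\,\Phi)\,dt$. This equals $\int\Phi\,dt$ when $\Phi$ decays along \eqref{eq:sep}.

On \eqref{eq:sep},
\[
\sqrt{10}\,\Phi_3=\zeta\mathsf s\big(5c^2-1-\mathsf s^2+\tfrac{10}3c(-2c+\ii\mathsf t)\big).
\]
Integration by parts gives $\int\ii\zeta\mathsf{st}=c\int\zeta\mathsf s$ and $\int\zeta\mathsf s^3=\frac12(\kappa^2+c^2)\int\zeta\mathsf s$. Hence
\[
[\Phi_3]=\frac{37c^2-24}{6\sqrt{10}}\int\zeta\mathsf s\,dt\neq0.
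\]
If $m_0\neq\rho m_1$, the function $M$ is thus a nonzero first harmonic, as found in \cite{FG}.

Now let $m_0=\rho m_1$. Since $\{D,h\}=0$, the term $h\phi_2$ contributes $O(|3c^2-1|)$. On \eqref{eq:sep},
\[
\Phi_4=J^2\big(1-7c^2+\tfrac1{15}\mathsf s^2\big)+E^2\big(21c^2-7-\tfrac{77}{15}\mathsf s^2\big)+56czJE.
\]
Put $I=\int\zeta^2\mathsf s^2$. We have $\int\ii\zeta^2\mathsf s^2\mathsf t=cI$, $\int\zeta^2\mathsf s^4=(4-6c^2)I$ and $(J^2)'+2\ii cJ^2=10\ii zJE$. Therefore
\[
[zJE]=-\frac{cI}{30},\quad [J^2]=-\frac I6,\quad[\mathsf s^2J^2]=\frac{(2c^2-1)I}3,\quad[E^2]=\frac I{10},\quad[\mathsf s^2E^2]=\frac{(2-3c^2)I}5 .
\]
At $c^2=1/3$ this gives
\[
[\Phi_4]=\Big(\frac29-\frac1{135}-\frac{77}{75}-\frac{28}{45}\Big)I=-\frac{968}{675}\,I\neq0.
\]
So $M=\Re(A_2e^{2\ii\gamma}+A_4e^{4\ii\gamma})$ with $|A_2|\asymp1$ and $|A_4|\lesssim1$. As a function of $2\gamma$, it has at most four zeros counted with multiplicity. Since its mean vanishes, at least two zeros have odd multiplicity, and so one is simple. Uniformity follows by compactness.
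\end{proof}

\section{Shadowing with freely chosen excursion times}\label{sec:shadow}

A \emph{state} is a tuple $(\bc_2,\E_3,\dots,\E_n)$ such that $0<|\bc_2|<1$, $0<e_j<1$, and no two consecutive $\bc_j$ are parallel. In this section and the next, we fix a compact set of states and consider solutions as long as their state stays in it. The set is chosen in Section \ref{sec:proof}.

\subsection{The normally hyperbolic cylinder}

We work in the variables of Proposition \ref{prop:nf}, in the region $d\leq\beta$, with the time
\[
\tau=\lambda t,\qquad\lambda=\frac{3\rho\mu_1m_2}{4L_1R_2^3}\Big|_{a_1=1}\asymp v.
\]
We use the following coordinates:
\begin{itemize}
\item $x$, with $c$ close to $1/\sqrt3$, together with $\Gamma$ and the frame of ellipse $2$;
\item $(a_1-1)/\beta$, $(a_2/R_2-1)/\beta$, and the scaled variables of planets $3,\dots,n$;
\item the mean longitudes of planets $1$ and $2$ in that frame, divided by the integer part of $\beta^{-4}$.
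\end{itemize}
The last item amounts to passing to a finite covering. The mean longitudes are smooth because $c>0$. They occur only in the remainder of Proposition \ref{prop:nf}, which is still $O(\beta^N)$ in the new coordinates.

In these coordinates the vector field is
\[
Z=Z_0+O(\eps),\qquad Z_0:\quad x'=\Gamma^{-3}X(x),\quad\text{all other coordinates constant.}
\]
By \eqref{eq:scales}, its components along planets $3,\dots,n$ are $O(\eps^3)$. The set $\{e_1=0\}$ is a normally hyperbolic invariant cylinder of $Z_0$, and its inner Lyapunov exponents vanish. We cut off $Z-Z_0$ outside a neighborhood of the region of interest, in order to work with a compact cylinder. Orbits on the cylinder need a time $\gtrsim1/\eps$ to reach the modified zone, so this affects the formulas below by exponentially small terms only.

We use the following form of Fenichel's theorem \cite{Fenichel,HPS,Jones}. Such a cylinder persists under smooth small perturbations, together with its stable and unstable manifolds and their strong foliations. These objects have any prescribed finite smoothness and depend smoothly on parameters. Straightening them gives a chart $(u,s,y)$, $|u|,|s|\leq\varrho$, around the perturbed cylinder $\Lambda$, in which
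\begin{equation}\label{eq:fen}
u'=\lambda_u\,u,\qquad s'=-\lambda_s\,s,\qquad y'=f(y)+us\,g.
\end{equation}
Here $\lambda_u,\lambda_s\geq\kappa_0>0$ and $g$ are functions of $(u,s,y)$, and all bounds are uniform. Giving a small weight to the angle $\arg J$ in the metric, we may assume that $\|Df\|\leq\kappa_0/10$. The constant $\varrho$ is fixed and small. The set $\{e_1=0\}$ is invariant under the first term of $\bar V$, so $e_1=O(\eps^2)$ on $\Lambda$.

\begin{lemma}\label{lem:split}
There are a compact interval $\mathcal I\subset(0,\varrho)$ and a time $\tau_*$, independent of $K$, such that the time-$\tau_*$ map $\Pi$ sends $\{u\in\mathcal I,\ s=0\}$ into the chart, and
\[
u\circ\Pi(u,0,y)=\sigma\,\mathsf b(u,y)\big(M(\gamma(u,y))+o(1)\big)\qquad\text{in }C^1.
\]
Here $|\mathsf b|\asymp1$, $|\partial_u\gamma|\asymp1$, and $\gamma(\cdot,y)$ makes more than a full turn on $\mathcal I$.
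\end{lemma}

\begin{proof}
Let $Z^*$ be the vector field of $F_1+F_2+\bar V_0+\Hout$. Its inner part has the first integrals $L_1,L_2,|C_2|,S$, and $(|S|-|C_2|)/L_1=c+O(\eps)$. After reduction it has one degree of freedom and is $O(\eps)$-close to the reduction of $Z_0$. So the invariant manifolds of its cylinder coincide. Subtracting from $\bar V_0$ its value at the saddle and normalizing, we obtain a first integral $D^*=D+O(\eps)$ which vanishes on these manifolds and is critical on the cylinder.

By Lemma \ref{lem:exp} and \eqref{eq:scales}, $Z=Z^*+\sigma Y$ with $Y=O(1)$. The $x$-component of $Y$ is a nonzero multiple of the Hamiltonian field of $\phi$, up to $O(\eps)$. Regard $\sigma$ as an independent parameter. Melnikov's formula \cite{Robinson} states that the values of $D^*$ on the perturbed unstable and stable manifolds differ by
\[
\sigma\int dD^*\cdot Y\,d\tau+O(\sigma^2)
\]
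in $C^1$, the integral being taken along the homoclinic orbits of $Z^*$. This integral is a nonzero multiple of $M(\gamma)+o(1)$.

Finally, $\gamma-ct$ is constant along a strong unstable fibre of $Z_0$ parametrized by \eqref{eq:sep}. So $\gamma$ varies monotonically along the fibre, and makes a full turn on a suitable segment.
\end{proof}

\subsection{Beams}

A \emph{beam} is a curve $u\mapsto(u,s(u),y(u))$, $|u|\leq\varrho$, such that
\[
|s|,\ |ds/du|,\ |dy/du|\leq\eps^{20}.
\]
For example, a strong unstable fibre is a beam.

\begin{proposition}\label{prop:shadow}
Given a beam at time $\tau_1$ and a zero $\gamma_*$ as in Lemma \ref{lem:mel}, there is a subarc whose orbits follow the homoclinic $x_{\gamma_*}$, up to $o(1)$, and are back in the chart at time $\tau_1+\tau_*$. For every $\tau\geq\tau_1+1/\eps$, those of these orbits which stay in the chart during $[\tau_1+\tau_*,\tau]$ form a beam at time $\tau$.
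\end{proposition}

\begin{proof}
By Lemmas \ref{lem:mel} and \ref{lem:split}, $u\circ\Pi$ has a zero on the beam at which its derivative is $\gtrsim\sigma$. A small subarc around this zero is mapped onto a graph over an interval $|u|\lesssim\sigma^2$. Its slope $k=(|\delta s|+|\delta y|)/|\delta u|$ is $\lesssim1/\sigma$.

Follow a point of this graph which stays in the chart during a time $\theta\geq1/(2\eps)$. At time $t\in[0,\theta]$ we have $|s|\leq\varrho e^{-\kappa_0t}$ and $|u|\leq\varrho e^{-\kappa_0(\theta-t)}$. For small $\varrho$, the variational equations of \eqref{eq:fen} give
\[
k'\leq-\tfrac12\kappa_0k+O(|s|)+O(|u|k^2).
\]
As long as $k\leq\sigma^{-2}e^{-\kappa_0t/4}$, we have $|u|k\leq\sigma^{-2}e^{-\kappa_0\theta/4}=o(1)$. The inequality then yields $k\lesssim\sigma^{-1}e^{-\kappa_0t/4}$, so the assumed bound is never reached. Hence $k$ and $s$ are exponentially small in $1/\eps$ at time $\theta$. The graph crosses $\{u=0\}$ and is expanded in $u$ by an exponentially large factor. Its part remaining in the chart is therefore a graph over $[-\varrho,\varrho]$.
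\end{proof}

This is a version of the exchange lemma \cite{Jones}. We say that the beam is \emph{fired} at time $\tau_1$. We may thus choose firing times $\tau_1,\tau_2,\dots$ successively, with gaps at least $1/\eps$, each choice being made in view of the current beam. An orbit of the last beam belongs to all the earlier ones. We record three properties.

\begin{enumerate}[(B1)]
\item Along these orbits $D=o(1)$ and $e_1\lesssim\eps^2+\sum_ke^{-\kappa_0|\tau-\tau_k|}$, where the final time is included among the $\tau_k$. This follows from \eqref{eq:fen}.

\item On a beam, the coordinates other than $x$ vary by $O(\eps)$, and those of planets $3,\dots,n$ vary by $O(\eps^3)$. Indeed, two orbits in a strong unstable fibre converge exponentially in the past, and the corresponding components of $Z$ have Lipschitz constants of these sizes.

\item Start from a fibre over a point of $\Lambda$ where $d=0$ and $3c^2-1=h_0\Gamma^3$, for a small constant $h_0>0$. Then, during any time bounded by a fixed power of $1/\beta$,
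\[
d=O(\beta^N),\qquad 3c^2-1=h_0\Gamma^3+o(1).
\]
The first estimate follows from Proposition \ref{prop:nf}. The second follows from the conservation of energy, because $\Hout$ and $\bar W$ are $o(v)$ by \eqref{eq:scales}.
\end{enumerate}
We fix $h_0$ so small that Lemma \ref{lem:mel} applies. By (B3), the construction can be continued as long as the state remains in the chosen compact set.

\section{The quadrupole moment as a control}\label{sec:quad}

Let $Q=\langle q_2\otimes q_2\rangle/a_2^2$. In the frame of ellipse $2$,
\[
Q=\operatorname{diag}(\mathsf A,0),\qquad\mathsf A=\tfrac12\operatorname{diag}(1+4e_2^2,\,1-e_2^2).
\]
Let $\mathcal G$ be the frame obtained from it by the smallest rotation which takes $\hat C_2$ to $\hat S$. This rotation has an angle $O(\eps)$. We decompose a symmetric matrix, written in the frame $\mathcal G$, into the components
\[
Q_0=(Q_{11}+Q_{22},Q_{33}),\qquad Q_1=Q_{13}+\ii Q_{23},\qquad Q_2=Q_{11}-Q_{22}+2\ii Q_{12}.
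\]
A rotation of angle $\theta$ about $S$ multiplies $Q_m$ by $e^{\ii m\theta}$. Since $S=(L_1J,|C_2|+L_1c)$ in the frame of ellipse $2$, we have
\begin{equation}\label{eq:Q}
Q_1=\frac{L_1}{|S|}\mathsf AJ+O(\eps^2),\qquad Q_m=Q_m^0+O(\eps)\quad(m=0,2),
\end{equation}
where $Q_m^0$ depends only on $|S|$ and $L_2$.

Consider first the flow of $\bar V$ alone, in the time $\tau$. The vector $S$ is fixed, and $\mathcal G$ turns about it by an angle $\psi$. We claim that
\begin{equation}\label{eq:psi}
\psi'=\omega+O(\eps^2),\qquad\omega=-\frac{3\bar V}{\lambda|S|}\asymp\eps.
\end{equation}
Indeed, the angular velocity of ellipse $2$ about its normal is the derivative of $\bar V/\lambda$ with respect to $|C_2|$, at fixed orientation. It equals $\omega+O(\eps^2)$ by Lemma \ref{lem:exp}. Passing to $\mathcal G$ changes this component of the angular velocity by $O(\eps^2)$. Finally, $\omega\asymp\eps$ by (B3).

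\begin{lemma}\label{lem:cohom}
Along the flow of $\bar V$, and near the separatrix,
\[
Q=Q_{\mathrm{ax}}+G'+\eps\R.
\]
The matrix $Q_{\mathrm{ax}}$ is a function of the first integrals and is invariant under rotations about $S$. The matrices $G=O(1/\eps)$ and $\R=O(1)$ are equivariant under rotations. Moreover $|\R|\lesssim e_1+\eps^2$, and
\[
\R_1=\frac{5L_1}{c\,\eps|S|}\,\mathsf A(zE)+O(\eps).
\]
\end{lemma}

\begin{proof}
Fix $|S|,L_1,L_2$. The reduced flow has a cylinder of hyperbolic periodic orbits, parametrized by the energy, on which $e_1=O(\eps^2)$. Let $\mathcal D_m=d/d\tau+\ii m\psi'$. This is the time derivative in a fixed frame, acting on components of order $m$.

Let $r$ be a function which is $O(\alpha)$ on this cylinder, and let $m\in\{1,2\}$. By \eqref{eq:psi}, the monodromy of $\mathcal D_m$ along a periodic orbit is at a distance $\asymp\eps$ from $1$. So $\mathcal D_mg=r$ has a unique periodic solution. It is the sum of a function of the first integrals, of size $O(\alpha/\eps)$, and of a term $O(\alpha)$. Extend the latter smoothly off the cylinder. Then $\mathcal D_mg=O(\alpha)$ everywhere, and $r-\mathcal D_mg$ vanishes on the cylinder. For $m=0$ the same holds once the mean of $r$ over the periodic orbit has been subtracted.

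For $m=0$, apply this to $r=Q_0-Q_0^0$ with $\alpha=\eps$, and put $Q_0^0$ and the mean of $r$ into $Q_{\mathrm{ax}}$. For $m=2$, apply it to $r=Q_2-\mathcal D_2\big(Q_2^0/(2\ii\omega)\big)$, which is $O(\eps)$ by \eqref{eq:Q} and \eqref{eq:psi}. For $m=1$, equations \eqref{eq:kozai} and \eqref{eq:Q} give
\[
r:=Q_1-\mathcal D_1\Big(\frac{L_1\Gamma^3}{c|S|}\mathsf A(\ii J)\Big)=\frac{5L_1}{c|S|}\mathsf A(zE)+O(\eps^2),
\]
and we can take $\alpha=\eps^2$. In each case $\R$ vanishes on the cylinder, which gives the bound on $|\R|$.
\end{proof}

We return to the full system. For a matrix $\M$, let $\M^\theta$ be its image under the rotation of angle $\theta$ about $S$.

\begin{proposition}\label{prop:control}
Consider a beam at time $t=0$, and let $\TT$ be the Keplerian period of planet $3$ at one of its points. There is a symmetric matrix $\M$, with $|\M|\lesssim1$ and $|\M_1|\gtrsim1$, which has the following property. Let $\theta:[0,1]\to\mathbb R$ be a step function, taken from a given finite set. Then one can reach a beam at a time $\TT(1+o(\eps^2))$ such that, along each of its orbits and for each $\varphi\in C^1[0,1]$,
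\[
\frac1\TT\int_0^\TT\varphi\Big(\frac t\TT\Big)\frac{q_2\otimes q_2}{R_2^2}\,dt=Q_{\mathrm{ax}}(0)\int_0^1\varphi+\eps^2\int_0^1\varphi(\ell)\,\M^{\theta(\ell)}\,d\ell+o(\eps^2)\|\varphi\|_{C^1}.
\]
Here $q_2$ is the original Jacobi coordinate.
\end{proposition}

\begin{proof}
By \eqref{eq:scales}, the interval has a length $\Theta=\lambda\TT\gtrsim K^{3/2}\eps^{-3}$ in the time $\tau$. During it, the scaled first integrals of $\bar V$, including the direction of $S$, change by $O(w_3\TT)=O(\eps^5)$.

The identity of Lemma \ref{lem:cohom} holds along the full flow with an error $O(w_3/(v\eps))=O(\eps^7)$. Also, $q_2\otimes q_2/R_2^2$ differs from $Q$ by $O(\beta)$ plus the $\tau$-derivative of a function $O(\beta)$. This follows by taking a primitive in $\ell_2$, and includes the effect of the change of variables. After an integration by parts, the derivative terms contribute $O(1/(\eps\Theta))=o(\eps^2)$. It remains to average $\eps\R$.

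Divide time into slots of length $k_0/\eps$, where $k_0\geq3$ is a constant so large that $\psi$ makes a full turn during each third of a slot. The number of slots tends to infinity, and one slot is a fraction $o(\eps^2)$ of $\Theta$. In the middle third of each slot, fire the beam at a moment when $\psi=\theta(t/\TT)+o(1)$. This is possible by (B2). The function $M$ changes by $o(1)$ during the interval, so we can use the same zero $\gamma_*$, up to $o(1)$, at all firings.

Let $\tau_0$ tend to infinity slowly enough as $K\to\infty$. Let $k_0\M$ be the integral of $\R$ along the solution $x_{\gamma_*}(\Gamma^{-3}\tau)$ over $|\tau|\leq\tau_0$, with the parameters frozen at their initial values and $\psi=0$. By (B1) and the bound on $|\R|$, we have $|\M|\lesssim1$. For the same reason, the integral of $\R$ over each slot is $k_0\M^{\theta}+o(1)$, except over the last one, where it is $O(1)$. Finally, $\int zE\,dt=150^{-1/2}\int\zeta\mathsf s^2dt\neq0$ by \eqref{eq:fourier}, and $\mathsf A$ is invertible. So $|\M_1|\gtrsim1$. Summing over the slots gives the formula.
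\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{One revolution}

\begin{lemma}\label{lem:convex}
Let $f(\ell,\theta)\in\mathbb R^p$ be continuous in $\ell\in[0,1]$ and in $\theta$, which ranges over a compact set. Assume that
\begin{equation}\label{eq:support}
\int_0^1\max_\theta\,\xi\cdot f(\ell,\theta)\,d\ell>0\qquad\text{for all }\xi\neq0.
\end{equation}
Then each open orthant contains $\int_0^1f(\ell,\theta(\ell))\,d\ell$ for some step function $\theta$. For a compact family of such $f$, finitely many step functions suffice, and the integrals can be kept at a uniform distance from the boundaries of the orthants.
\end{lemma}

\begin{proof}
The closure of the set of these integrals is convex, since two step functions can be interlaced on a fine partition. Its support function is the left side of \eqref{eq:support}. So it contains a ball around $0$. The last assertion follows by continuity and compactness.
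\end{proof}

Let $\iota$ be the angle between $S$ and $C_3$.

\begin{lemma}\label{lem:three}
During one revolution of planet $3$, of period $\TT$, one can prescribe the signs of the increments of $|S|$, $S\cdot\hat C_3$ and $L_3$. These increments have size $\asymp\eps^2w_3\TT$. Meanwhile:
\begin{itemize}
\item $S$ turns about $C_3$ by an angle $w_3\TT R_2^{-1/2}(k_1\cos\iota+o(1))$;
\item $\be_3$ turns in its plane by an angle $w_3\TT R_3^{-1/2}(k_2(3\cos^2\iota-1)+o(1))$.
\end{itemize}
Here $k_1,k_2$ are functions of the state with $|k_1|,|k_2|\asymp1$.
\end{lemma}

\begin{proof}
Up to relative errors $o(\eps^2)$, planet $3$ makes exactly one turn on a Keplerian ellipse. This holds for all orbits of the beam, by (B2). Denote this motion by $r(\ell)$, $\ell\in[0,1]$, in scaled variables. By \eqref{eq:force}, the three increments are, up to nonzero factors $\asymp w_3\TT$ and errors $o(\eps^2w_3\TT)$, the time averages of
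\[
\mathcal B(\ell)Q=\big(\hat S\cdot(r\times\ff),\ \hat C_3\cdot(r\times\ff),\ \dot r\cdot\ff\big),\qquad\ff=\ff(Q,r(\ell)),
\]
evaluated at $Q=q_2\otimes q_2/R_2^2$. We have used that the motion of $\hat C_3$ contributes a relative amount $O(|S|/|C_3|)=o(\eps^2)$.

For a constant matrix which is axisymmetric about $S$, the averaged potential of planet $3$ is a multiple of
\begin{equation}\label{eq:J2}
(3\cos^2\iota-1)\,L_3^{-3}|C_3|^{-3}.
\end{equation}
It does not depend on the pericenter. So the mean torque is orthogonal to $S$ and to $C_3$, and the mean power vanishes. In other words, $\int\mathcal B\,Q\,d\ell=0$ for such a matrix. By Proposition \ref{prop:control}, the averages are therefore
\[
\eps^2\Big(\int_0^1\mathcal B(\ell)\M^{\theta(\ell)}d\ell+o(1)\Big).
\]

We check \eqref{eq:support}. The maximum of a real function of $\theta$ is at least its mean plus the modulus of its first Fourier coefficient. Here the mean integrates to zero in $\ell$, as we have just seen. So it suffices to show that the first Fourier coefficient is not identically zero in $\ell$.

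Use coordinates in which $\hat S$ is the third axis and
\[
\hat r=(\cos\vartheta,\ \cos\iota\sin\vartheta,\ \sin\iota\sin\vartheta).
\]
As $\M_1\neq0$, the coefficient is a nonzero multiple of the derivative of
\[
r_3(r_1+\ii r_2)|r|^{-5}=|r|^{-3}\sin\iota\;Y(\vartheta),\qquad Y=\sin\vartheta\,(\cos\vartheta+\ii\cos\iota\sin\vartheta),
\]
along the vector $\xi_1\hat S\times r+\xi_2\hat C_3\times r+\xi_3\dot r$. Suppose that it vanishes identically. Since $\sin\iota\neq0$, we get, with $\alpha=\xi_2+\xi_3\dot\vartheta$,
\[
\alpha\,\partial_\vartheta Y+\Big(\ii\xi_1-3\xi_3\frac{d}{d\ell}\log|r|\Big)Y=0.
\]
Thus $\alpha$ vanishes at the zeros of $Y$, which are simple. Multiplying by $\bar Y$ and taking imaginary parts gives
\[
\alpha\cos\iota+\xi_1(\cos^2\vartheta+\cos^2\iota\sin^2\vartheta)=0.
\]
Letting $\vartheta\to0$, we find $\xi_1=0$. If $\cos\iota\neq0$, then $\alpha\equiv0$. If $\cos\iota=0$, then $\alpha$ vanishes at the four zeros of $Y$. But $\dot\vartheta$ takes each value at most twice, because $e_3>0$. So $\xi=0$, and Lemma \ref{lem:convex} applies.

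The two rotations are the classical precessions given by \eqref{eq:J2}. Its coefficient does not vanish, since $Q_{\mathrm{ax}}=\frac12(1+\frac32e_2^2)(\mathrm{Id}-\hat S\otimes\hat S)+o(1)$.
\end{proof}

For the other planets, the control will be the eccentricity vector of the preceding planet. Let $Q(\bc,\be)$ be the Keplerian mean of $q\otimes q$ on the ellipse $(\bc,\be)$. For an ellipse $\E=(\bc',\be')$ with Keplerian motion $r(\ell)$, let $\mathcal B_\E(\ell)Q\in\mathbb R^5$ consist of
\[
r\times\ff\qquad\text{and the component orthogonal to $\bc'$ of}\qquad\ff\times(r\times\dot r)+\dot r\times(r\times\ff),
\]
where $\ff=\ff(Q,r)$. Up to positive factors, these are the rates of change of $\bc'$ and $\be'$ under the force $\ff$.

\begin{lemma}\label{lem:outer}
Let $(\bc,\E)$ range over a compact set on which $\bc$ and $\bc'$ are not parallel. There is $e_*<1$ such that $f(\ell,\be)=\mathcal B_\E(\ell)Q(\bc,\be)$ satisfies \eqref{eq:support} when $\be\perp\bc$ ranges over $\frac12\leq|\be|\leq e_*$.
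\end{lemma}

\begin{proof}
Let $\be$ tend to a unit vector $u\perp\bc$. Then the semimajor axis $a$ of $(\bc,\be)$ tends to infinity, and $Q/a^2\to\frac52u\otimes u$. Suppose that $\xi\cdot\mathcal B_\E(\ell)(u\otimes u)>0$ for some $\ell$ and $u$. Then the maximum in \eqref{eq:support} tends to $+\infty$ uniformly near this $\ell$ as $e_*\to1$, and it is bounded below elsewhere. By compactness, it is enough to find such $\ell$ and $u$ for each $\xi=(\xi_1,\xi_2)\neq0$, where $\xi_2\perp\bc'$.

Assume that there are none. The force $\ff(u\otimes u,r)$ is a positive multiple of
\[
2(u\cdot\hat r)u+(1-5(u\cdot\hat r)^2)\hat r.
\]
For each $r$ we can take $u\perp r$, and the force is then radial. This gives $\xi_2\cdot(r\times\bc')\leq0$ along the whole ellipse, and so $\xi_2=0$.

It follows that $(u\cdot r)\,\xi_1\cdot(r\times u)\leq0$ for all $u\perp\bc$ and $r\perp\bc'$. Two linear forms whose product does not change sign are proportional. Hence the quotient of the bilinear forms $\xi_1\cdot(r\times u)$ and $u\cdot r$ is locally independent of $u$ and of $r$. So the first form is a constant multiple of the second. Taking $u=r$ on the intersection of the two planes shows that the constant is zero. The vectors $r\times u$ span $\mathbb R^3$, because the planes are distinct. Thus $\xi_1=0$, a contradiction.
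\end{proof}

\subsection{Induction on the planets}

We will repeatedly use the following elementary \emph{feedback rule}. Suppose that, at each revolution, we can prescribe the signs of the increments of some coordinates. Suppose that the $i$-th increment has size $\asymp\varsigma_i=o(1)$, and that the coordinates oscillate by $o(1)$ during the revolution. Choose each sign so as to move towards a given goal. Then the $i$-th coordinate comes within any fixed distance of its goal in $O(1/\varsigma_i)$ revolutions, and remains there. Meanwhile, the point stays close to the box spanned by its initial position and the goal. With finitely many intermediate goals, one can thus follow any path. The rule requires the coordinates to be known only up to $o(1)$. By (B2), it can therefore be applied to a whole beam.

Let $\U_j$ be the set of truncated states $(\bc_2,\E_3,\dots,\E_j)$, and put $R_{n+1}=R_n^3$. During a time $O(R_{j+1}^{3/2})$, the vector $\bc_j$ and the ellipses of planets $j+1,\dots,n$ change by $o(1)$. This follows from \eqref{eq:force}, from $w_{j+1}R_{j+1}^{3/2}=o(R_j^{1/2})$, and from the fact that $S_j=C_j+o(R_j^{1/2})$.

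\begin{proposition}\label{prop:induction}
Let $3\leq j\leq n$, let $\K\subset\U_j$ be compact and let $\delta>0$. There is a compact set $\K'\subset\U_j$ with the following property. Suppose that the truncations of the states allowed in Section \ref{sec:shadow} fill a neighborhood of $\K'$, and that the ellipses of planets $j+1,\dots,n$ are initially well inside the allowed region. Then there is $B$ such that the following holds for large $K$.

Take a beam at time $0$ with truncated state in $\K$, and a target in $\K$ which has the same $\bc_j$ up to $o(1)$. Take $T$ with $BT_j\leq T=O(R_{j+1}^{3/2})$. Then one can reach a beam, at a time $T'\in[T,T+BT_j]$, along whose orbits:
\begin{enumerate}[(i)]
\item the truncated state stays in $\K'$;
\item $\E_j$ is $\delta$-close to its target during $[BT_j,T']$;
\item the whole truncated state is $\delta$-close to the target at time $T'$.
\end{enumerate}
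\end{proposition}

\begin{proof}
\emph{The case $j=3$.} Up to $o(1)$, the three quantities in Lemma \ref{lem:three} are scaled versions of $\Gamma$, $\Gamma\cos\iota$ and $\sqrt{a_3/R_3}$. The remaining coordinates are the azimuth of $\bc_2$ about $\bc_3$ and the angle $g$ of $\be_3$ in the plane orthogonal to $\bc_3$. The vector $\bc_3$ is constant up to $o(1)$. Put
\[
t_2=R_2^{1/2}/w_3,\qquad t_3=R_3^{1/2}/w_3.
\]
By Lemma \ref{lem:three} and the feedback rule, $(\Gamma,\iota)$ can be moved to any goal in a time $O(R_2t_2)$. Likewise $a_3$ can be moved to any goal in a time $O(R_2t_3)=O(T_3)$. These quantities can then be held at their goals. The angle $g$ moves at a speed $O(1/t_3)$, and
\[
R_2t_2/t_3=(R_2^3/R_3)^{1/2}=o(1).
\]
So $g$ changes by $o(1)$ while $(\Gamma,\iota)$ is being moved.

First bring $a_3$ to its target, and hold it there from then on. When $\cos\iota$ is held near $1/3$, the angle $g$ turns at a speed $\asymp1/t_3$. When it is held near $2/3$, the angle $g$ turns the other way. Switching between these two values, we bring $g$ to its target in a time $O(t_3)$ and hold it there until time $T$.

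Then bring $(\Gamma,\iota)$ to its target, which we first perturb slightly so that $|\cos\iota|\gtrsim\delta$. Hold it there until the azimuth of $\bc_2$ has the required value. This takes a time $O(t_2/\delta)$. During these last two operations $g$ changes by $o(1)$. All the paths used can be chosen in a compact subset of $\U_3$ depending only on $\K$ and $\delta$.

\medskip
\emph{From $j$ to $j+1$.} The vector $\bc_{j+1}$ is constant up to $o(1)$. We use five coordinates: the vector $S_j/(\mu_j\sqrt{M_jR_j})=\bc_j+o(1)$, and the projection of $\be_{j+1}$ to the plane orthogonal to $\bc_{j+1}(0)$. They range over the connected open set
\[
(\mathbb R^3\setminus\mathbb R\,\bc_{j+1}(0))\times\{\be\in\mathbb R^2:0<|\be|<1\}.
\]
Join their initial value to the target by a chain of intermediate goals. By compactness, we can take chains of bounded length, whose boxes lie in a compact set depending only on $\K$. On this set, Lemmas \ref{lem:outer} and \ref{lem:convex} provide $e_*$ and finitely many step functions $\be(\ell)$, which are read in a frame adapted to $\bc_j$.

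Consider one revolution of planet $j+1$, of period $\TT\asymp R_{j+1}^{3/2}$, and one of these step functions. On each of its steps, apply the induction hypothesis with a small precision $\delta'$ and the target $\E_j=(\bc_j,\be(\ell))$. Complete this target by values for the inner planets, taken so that all targets lie in a fixed compact subset of $\U_j$. Each application ends $\delta'$-close to its target. So all applications start in a fixed compact subset of $\U_j$, however many revolutions we make.

The transitions last $O(T_j)=o(\TT)$. The period of planet $j$ is $o(\TT)$ too, and its ellipse changes by $o(1)$ during one period. So in \eqref{eq:force} we may replace $q_j\otimes q_j/R_j^2$ by $Q(\bc_j,\be(\ell))$. Up to nonzero factors, the increments of the five coordinates are therefore the components of
\[
\int_0^1\mathcal B_{\E_{j+1}}(\ell)\,Q(\bc_j,\be(\ell))\,d\ell+O(\delta')+o(1).
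\]
The factors have size $w_{j+1}\TT R_j^{-1/2}=o(1)$ for the first three coordinates, and $w_{j+1}\TT R_{j+1}^{-1/2}$ for the last two. If $\delta'$ is small, we can thus prescribe the five signs.

The feedback rule brings the five coordinates to their targets in a time $O(R_{j+1}^{1/2}/w_{j+1})=O(T_{j+1})$, and holds them there until time $T$. A last application of the induction hypothesis brings $\be_j$ and the inner planets to their targets. It lasts $O(T_j)$, and so moves the five coordinates by $o(1)$.

The compact sets and the precisions are chosen from the outermost planet inwards. These choices do not involve the constants of Sections \ref{sec:shadow} and \ref{sec:quad}, which are fixed afterwards. So there is no circularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a small perturbation of the itinerary, we may assume that its terms define states. Let $\K\subset\U_n$ be a compact neighborhood of them. Start from a beam as in (B3), located over the first term of the itinerary. Apply Proposition \ref{prop:induction} with $j=n$ and $T=BT_n$ to each of the following terms in turn. This is legitimate because the conservation of the angular momentum keeps $\bc_n$ constant up to $o(1)$, and because the total time is bounded by a power of $1/\beta$.

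Only the direction of $\be_2$ has not been prescribed. By \eqref{eq:psi}, it makes a full turn during each slot, while the state changes by $o(1)$. So we can choose $t_k$ in the last slot of the $k$-th stage.

Any orbit of the final beam follows the itinerary. It is $b$-separated for some $b>0$ independent of $K$, because the state stays in $\K'$, $a_1$ and $a_2/R_2$ stay close to $1$, and $e_1^2\leq1-c^2$. By continuity of the flow, nearby initial conditions have the same properties.
\end{proof}

\section{Stability: proof of Theorem \ref{thm:stab} and Corollary \ref{cor:time}}\label{sec:stab}

\subsection{Fixed masses}

In the variables of Proposition \ref{prop:nf}, $L_1$ and $L_2$ are constant up to $O(\beta^N)$ during the time $T$. By the conservation of energy, $\Delta F_3\lesssim v=R_2^{-3}$. Returning to the original variables changes $a_1$ and $a_2/R_2$ by $O(\beta)$, and $F_3$ by $O(R_3^{-3/2}\beta)=O(v)$. This proves part (b) of Theorem \ref{thm:stab}.

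\subsection{The planetary problem}

Now $R_2$ is fixed and $\rho\to0$, so that $H=F_1+F_2+F_3+O(\rho)$. We describe a point of the phase space of planet $j$ by $L_j$ and by its \emph{shape}, namely the homothetic point with semimajor axis $1$. The flow of $L_j$ acts on the shape only. We use the periodic averaging of \cite{Lochak} in the following form.

\begin{lemma}\label{lem:per}
Let $I$ be a linear combination of the $L_j$ whose flow is $\TT$-periodic, with $\TT\gtrsim1$. Consider the Hamiltonian $I+G+f$, where $G$ is a function of the $L_j$. Take as coordinates the shapes and rescaled versions of the $L_j$. Assume that $f=O(\alpha)$ with $\alpha\leq1$, and that the Poisson tensor is $O(\eta/\alpha)$. Assume also that the vector field of $G$ is $O(\eta)$, and that $\TT\eta\lesssim\rho^a$ for some $a>0$.

Then finitely many time-one maps of Hamiltonians $O(\TT\alpha)$ transform $I+G+f$ into $I+G+\bar f+O(\rho^N)$, where $\bar f=O(\alpha)$ commutes with $I$. In the old variables, the new function $I$ is $I+f-\langle f\rangle_I+o(\alpha)$, where $\langle f\rangle_I$ is the average along the flow of $I$. Any combination of the $L_j$ which commutes with $f$ is preserved.
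\end{lemma}

\begin{proof}
Let $\varphi_t$ be the flow of $I$. The function $\chi=\TT^{-1}\int_0^\TT t\,(f-\langle f\rangle_I)\circ\varphi_t\,dt$ is $O(\TT\alpha)$ and satisfies $\{\chi,I\}=f-\langle f\rangle_I$. Its time-one map replaces $f$ by $\langle f\rangle_I+O(\TT\eta\alpha)$. Iterate; each step gains a factor $O(\TT\eta)$.
\end{proof}

We prove part (a) of Theorem \ref{thm:stab} in two cases. In each we work while the relevant actions stay within a distance $r$ of their initial values, and show that they move by $o(r)$. So they never leave this domain.

\paragraph{Case 1: $R_3\leq\rho^{-1/100}$.} Let $\nu^0$ be the initial value of $(\nu_1,\nu_2,\nu_3)$. Dirichlet's theorem gives a vector $\omega$ such that $I=\omega\cdot L$ has a $\TT$-periodic flow and
\[
1\lesssim\TT\lesssim\rho^{-1/10},\qquad|\nu^0-\omega|\lesssim\rho^{1/20}/\TT.
\]
Let $r=\rho^{1/40}/\TT$ and $\delta L=L-L(0)$. In the coordinates $\delta L/r$, Lemma \ref{lem:per} applies with $\alpha=\rho$ and $\eta=r$. It gives $|\omega\cdot\delta L|\lesssim\rho$. The function $\sum F_j$ is conserved up to $O(\rho)$, and its Hessian is at most a negative constant times $R_3^{-2}$. Hence
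\[
R_3^{-2}|\delta L|^2\lesssim|\nu^0-\omega|\,|\delta L|+\rho.
\]
So $|\delta L|\lesssim\rho^{3/100}/\TT+R_3\rho^{1/2}=o(r)$, which proves (a) in this case.

\paragraph{Case 2: $R_3\geq\rho^{-1/100}$.} Approximate only $(\nu_1,\nu_2)$. Dirichlet's theorem gives $I=\omega_1L_1+\omega_2L_2$, with a $\TT$-periodic flow, such that
\[
1\lesssim\TT\lesssim\rho^{-1/400},\qquad|(\nu_1^0,\nu_2^0)-\omega|\lesssim\eta:=\rho^{1/400}/\TT.
\]
Rescale $L_1,L_2$ by $r=\rho^{1/200}$, and use the scaled variables for planet $3$. Lemma \ref{lem:per} applies with $\alpha=\rho$. The transformation changes $L_1,L_2$ by $O(\TT\rho)$ and $F_3$ by $O(R_3^{-3/2}\TT\rho)=o(\rho)$.

In the new variables, $I$ is conserved up to $O(\rho^N)$, and so is
\[
\bar H=F_1+F_2+F_3+\bar f,\qquad|\bar f|\leq A_0\rho.
\]
On the line $I=I(0)$, write $F_1+F_2=\mathsf h(L_1)$. Then $-\mathsf h''\asymp1$. Let $A$ be a large constant and $\varpi=A\rho^{1/2}+R_3^{-3/4}$, so that $\varpi\lesssim\rho^{3/400}$. We claim that
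\begin{equation}\label{eq:claim}
\Delta F_3\lesssim\varpi^2.
\end{equation}
This is trivial if $\rho R_3\gtrsim1$, so we assume that $\rho R_3$ is small. It is also clear if $|\mathsf h'|<\varpi$ throughout $[0,T]$, for then $\Delta\mathsf h\lesssim\varpi^2$.

Suppose then that $|\mathsf h'|=\alpha_*\geq\varpi$ at some time $t_*$. Replace the coordinate $L_3$ by $k=(F_3-F_3(t_*))/\rho$, and consider the region
\[
|k|\leq30A_0,\qquad|L_1-L_1(t_*)|\leq100A_0\,\rho/\alpha_*.
\]
There $|\mathsf h'|=\alpha_*(1+O(A^{-2}))$. So, on $I=I(0)$, the equation $\bar H=\bar H(t_*)$ can be solved as
\[
L_1=L_1(t_*)+f,
\]
where $f=O(\rho/\alpha_*)$ is a function of $k$ and of the shapes, and commutes with $I$. The flow of $L_1$ preserves $k$. Hence the oscillation of $f$ along this flow is at most $4A_0\rho/\alpha_*$.

In the coordinates $L_1$, $L_2$, $k$ and the shapes, the Poisson tensor is $O(1+R_3^{-3/2}/\rho)=O(\varpi^2/\rho)$. So Lemma \ref{lem:per} applies to the Hamiltonian $L_1-f$, with $\TT=2\pi$, $\alpha=\rho/\alpha_*$ and $\eta=\varpi$. It provides a function $\hat L_1$ such that
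\[
|\hat L_1-L_1|\leq5A_0\,\rho/\alpha_*,\qquad\{\hat L_1,I\}=0,\qquad\{\hat L_1,L_1-f\}=O(\rho^N).
\]
Now $\bar H-\bar H(t_*)$ is a combination of $L_1-L_1(t_*)-f$ and $I-I(0)$. The coefficients are smooth and bounded by fixed powers of $1/\rho$. Both functions are $O(\rho^N)$ along the solution. Therefore $\hat L_1$ is conserved up to $O(\rho^N)$.

It follows that $|L_1-L_1(t_*)|\leq11A_0\rho/\alpha_*$. By the conservation of $\bar H$, we then have $|k|\leq25A_0$. So the solution does not leave the region, before or after $t_*$, and \eqref{eq:claim} is proved.

From \eqref{eq:claim} we get $\Delta\mathsf h\lesssim\varpi^2$. By concavity, $\Delta L_1+\Delta L_2\lesssim\varpi=o(r)$. Finally,
\[
\Delta a_3/R_3\lesssim R_3\,\Delta F_3\lesssim\rho R_3+R_3^{-1/2}\leq\rho R_3+\rho^{1/200}.
\]
This completes the proof of Theorem \ref{thm:stab}.\qed

\begin{proof}[Proof of Corollary \ref{cor:time}]
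For the upper bound, apply Theorem \ref{thm:main} with $P=4$, $R_3=KR_2^3/\rho$ and an itinerary which triples $a_3$. Then $T_3\asymp\rho^{-9/2}$.

For the lower bound, suppose that a semimajor axis doubles in a time $T\leq\rho^{-5}$. By Theorem \ref{thm:stab}(a), it must be $a_3$, and $R_3\gtrsim1/\rho$. Then \eqref{eq:speed} gives $T\gtrsim R_3^{7/2}/\rho\gtrsim\rho^{-9/2}$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:exp}}\label{app}

\paragraph{First-order terms.} These are classical; see \cite{FG,Will}. We give a short derivation. Take $a_1=1$, and let $\mathbf v\in\mathbb C^3$ satisfy $\mathbf v\cdot\mathbf v=0$. Put $\mathsf e=\be_1\cdot\mathbf v$ and $\mathsf j=\tilde C_1\cdot\mathbf v$. In terms of the eccentric anomaly $u$,
\[
q_1\cdot\mathbf v=\mathsf a\cos u+\mathsf b\sin u-\mathsf e,\qquad\mathsf a^2+\mathsf b^2=\mathsf e^2-\mathsf j^2,\qquad e_1\mathsf a=\mathsf e,\qquad d\ell_1=(1-e_1\cos u)\,du.
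\]
The means of $(q_1\cdot\mathbf v)^k$ for $k=2,3,4$ are therefore
\[
\tfrac12(5\mathsf e^2-\mathsf j^2),\qquad-\tfrac58(7\mathsf e^3-3\mathsf e\mathsf j^2),\qquad\tfrac38(21\mathsf e^4-14\mathsf e^2\mathsf j^2+\mathsf j^4).
\]
Choose $\mathbf v=(1-\theta^2,\ii(1+\theta^2),2\theta)$, so that $\mathsf e=E+2\theta z-\theta^2\bar E$ and $\mathsf j=J+2\theta c-\theta^2\bar J$. The coefficient of $\theta^2$ in $(q_1\cdot\mathbf v)^k$ is a nonzero real multiple of the solid harmonic of degree $k$ and order $k-2$. Using the constraints on $x$, we find that the three means have the coefficients
\[
-h,\qquad\tfrac{15}8\Phi_3,\qquad-\tfrac32\Phi_4.
\]

Let $\vartheta$ be the true anomaly of planet $2$. The term of degree $k$ in \eqref{eq:legendre} contains the harmonics $e^{\ii m\vartheta}$ with $|m|\leq k$ and $m\equiv k\pmod 2$. The mean of $|q_2|^{-k-1}e^{\ii m\vartheta}$ vanishes for $|m|\geq k$. It is positive for $|m|<k$ when $e_2>0$. So the term $k=2$ gives the stated multiple of $h$. The term $k=3$ gives a nonzero multiple of $\sigma_{13}\Re\Phi_3$. The term $k=4$ gives a nonzero multiple of $\sigma_{14}\Re\Phi_4$, plus a function independent of $\gamma$.

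Since $\sigma_{13}=(m_0-\rho m_1)/M_1$ and $\beta\leq\eps^3$, this proves the lemma when $m_0\neq\rho m_1$.

\paragraph{Equal masses.} Now $\rho=1$, $\sigma_{13}=\sigma_{15}=0$ and $\sigma_{14}>0$. We must also consider the second-order term of the averaging, whose size is $\beta v=\eps^3v$. Harmonics with $k_1\neq0$ contribute only $O(v^2)$ to it. So, up to $O(\eps^5v)$, this term is
\[
\tfrac12\big\langle\{U+\langle U\rangle,\chi\}\big\rangle,
\]
where $U$ is the term $k=2$ of $V_{12}$ averaged over $\ell_1$, and $\nu_2\,\partial_{\ell_2}\chi=U-\langle U\rangle$. By the formula above for $k=2$,
\[
U=U_0+U_2,\qquad U_0=hf_0,\qquad U_2=\Re(\bar\Phi_2f_2),\qquad\Phi_2=5E^2-J^2.
\]
Here $f_0$ and $f_2$ are multiples of $|q_2|^{-3}$ and $|q_2|^{-3}e^{2\ii\vartheta}$. They depend only on $\ell_2,L_2,|C_2|$ and $L_1$.

Accordingly $\chi=\chi_0+\chi_2$, with $\chi_0=hg_0$ and $\chi_2=\Re(\bar\Phi_2g_2)$. We may add to $g_2$ any function of $L_1,L_2,|C_2|$; this freedom is discussed in \cite{Tremaine}. We choose it so that $\langle f_0g_2\rangle=0$. There are then three kinds of terms.
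\begin{itemize}
\item The term $\langle\{U_0+\langle U\rangle,\chi_0\}\rangle$ is independent of $\gamma$.

\item The term $\langle\{U_2,\chi_2\}\rangle$ has only the harmonics $0$ and $\pm4$. Since $\{\Phi_2,\Phi_2\}=0$, the harmonics $\pm4$ come from brackets with $f_2$ or $g_2$. These involve only the bracket of planet $2$, which carries a factor $\eps$. So these harmonics are $O(\eps^4v)$, and they give $\phi_4$.

\item The Keplerian derivative of $\{\chi_2,\chi_0\}$ has zero mean. Hence the mixed terms add up to $\langle\{U_0,\chi_2\}\rangle$. The function $h$ commutes with $\ell_2,L_2,|C_2|$ and $L_1$, so this equals
\[
h\,\langle\{f_0,\chi_2\}\rangle+\Re\big(\{h,\bar\Phi_2\}\langle f_0g_2\rangle\big)=h\,\langle\{f_0,\chi_2\}\rangle.
\]
Again only the bracket of planet $2$ is involved. So this term is $\eps^4v\,h\phi_2$, with $\phi_2=O(1)$.
\end{itemize}
All further terms are $O(\eps^5v)$, and the lemma follows.\qed

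\end{document}
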